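\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\sO}{\mathsf O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm i}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\kam}{\textsc{kam}}

\begin{document}
\title{Quantitative \kam\ theory for infinitely many planets}
\author{Claude}
\date{Autonomous unpublished manuscript}
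\maketitle

\begin{abstract}
We extend Arnold's theorem on the stability of planetary motions to Newton's equations with infinitely many planets in space. A finite system, moving near a non--degenerate \kam\ torus, is surrounded by a sequence of distant planets, each drawn at random among the Kepler ellipses contained in its own spherical shell. The radii of the shells may grow geometrically, with any ratio, or like a power of the index. Each mass is at most the inverse tenth power of the radius. We prove that, with probability close to one, the motion is almost periodic, with three independent frequencies for each of these planets. No threshold depends on their number.\\
To our knowledge, these are the first maximal invariant tori constructed for an infinite Newtonian system.
\end{abstract}

\tableofcontents

\section{Overview}

\paragraph{1.1 A \kam\ theorem for infinitely many bodies}
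We study Newton's equations
\begin{equation}\label{newton}
\ddot q_i=\sum_{l\ne i}m_l\,\frac{q_l-q_i}{|q_l-q_i|^3},\qquad q_i\in\R^3,
\end{equation}
for countably many bodies. A finite number $N\ge3$ of them, of total mass $M_0$, form the \emph{core}. The others, called \emph{planets}, form a finite or infinite sequence $j=1,2,\dots$. \emph{System $j$} consists of the core and the first $j$ planets, and $M_j$ is its mass. The Jacobi vector of planet $j$ is its position relative to the barycentre of system $j-1$. Its \emph{instantaneous ellipse} is the orbit of $\ddot x=-M_jx/|x|^3$ issued from this vector and its velocity.

Let $\Sigma_j$ be the set of barycentric states of system $j$ whose angular momentum is a positive multiple of the vertical unit vector $e_3$. It is an invariant symplectic manifold of dimension $2d+6j$, where $d=3N-4$. We make two assumptions on the core.
\begin{itemize}
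\item[(A$_1$)] $\Sigma_0$ contains a collisionless, real--analytic, invariant $d$--torus $\cT$, on which the flow is analytically conjugate to a Diophantine linear flow. The Hessian of the Birkhoff normal form at $\cT$ is invertible.
\item[(A$_2$)] The \emph{oblateness} $\Delta_*$, that is, the mean over $\cT$ of $\frac12\sum_{\rm core}m_i\big(|q_i|^2-3(q_i\cdot e_3)^2\big)$, is not zero.
\end{itemize}
To planet $j$ we assign a shell $a_j\le|x|\le b_j$. The assumption on the planets involves three numbers $\iota$, $\Lambda$, $R$.
\begin{itemize}
\item[(A$_3$)] $a_1>R$ and, for all $j$,
\[
1+a_j^{-\iota}\le\frac{b_j}{a_j}\le\Lambda,\qquad \frac{a_{j+1}}{b_j}\ge1+a_j^{-\iota},\qquad 0<m_j\le a_j^{-10}.
\]
\end{itemize}
Let $\cS_j$ be the set of all Jacobi positions and velocities of planet $j$ whose instantaneous ellipse lies in the shell. Probability will always refer to the product of the normalized Liouville measures.

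We call a datum in $\Sigma_0\times\prod_j\cS_j$ \emph{regular} if it is the initial value of a collisionless solution of \eqref{newton}, defined for all times, with the following two properties.
\begin{itemize}
\item[--] In the barycentric frame the solution is $t\mapsto K(\theta+\omega t)$. Here $K$ is a topological embedding of $\T^d\times\prod_j\T^3$ in phase space, for the product topologies, and the components of $\omega$ are rationally independent.
\item[--] The $j^{\rm th}$ instantaneous ellipse never leaves its shell. Its semi--major axis divided by $a_j$, its eccentricity and its inclination to the invariable plane vary by less than $a_j^{-1/6}$.
\end{itemize}

\begin{theorem}\label{main}
There is an absolute constant $\iota>0$ with the following property. Assume {\rm(A$_1$)}, {\rm(A$_2$)} and fix $\Lambda>1$. Then there are a number $R_*$ and neighbourhoods $\cN_R\subset\Sigma_0$ of $\cT$, of width comparable to $R^{-1/25}$, such that, for $R\ge R_*$ and every finite or infinite sequence of planets satisfying {\rm(A$_3$)}, the regular data contain a Borel subset of
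\[
\cP:=\cN_R\times\prod_j\cS_j
\]
of probability at least $1-R^{-\iota/2}$.
\end{theorem}

Some comments are in order.
\begin{itemize}
\item[(i)] For $R$ large, (A$_3$) allows a Titius--Bode law $a_j=R\lambda^j$, $b_j=\sqrt\lambda\,a_j$, with any $\lambda>1$. For $j_0$ large it also allows $a_j=(j+j_0)^{1/\iota}$, $b_j=(j+j_0+\frac12)^{1/\iota}$. In the latter case $a_{j+1}/a_j\to1$, and the masses may decay like a power of $j$. The masses need not be ordered and obey no lower bound. The inclinations are arbitrary. With $n<\infty$ planets one obtains $(d+3n)$--dimensional tori, and neither $R_*$ nor the measure bound depends on $n$.

\item[(ii)] Maximal tori for infinite systems of oscillators or rotators go back to \cite{FSW,Po,ChPe}. The closest work is by Dolgopyat, Fayad and Paradela \cite{DFP}, who treat all--to--all interactions among particles with exponentially decaying masses, and give a solar system with infinitely many bodies as a motivation. Their potentials are smooth and bounded, their uncoupled motions are uniformly non--degenerate, and their tori are abundant with respect to singular measures. Cong, Ding, Zhang and Zhao \cite{CDZZ}, aiming at polynomial decay, reach the rate $\exp(-\log^\sigma j)$, $\sigma>2$. These theorems do not apply to \eqref{newton}, where each planet is properly degenerate and the frequencies accumulate at zero.

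\item[(iii)] The strategy comes from Pinzari and Liu \cite{PL}. They find maximal tori inside a region whose relative size is a power of the small parameter, by pushing the normal form to so high an order that the \kam\ losses are a still higher power. We use this device first at $\cT$, and then at every scale: when the planets up to distance $Y$ have been included, the remainder is $Y^{-4}$ on action boxes of side $Y^{-1/25}$. As in the Diophantine conditions with two or more scales of \cite{CP10,Pi,PL}, each divisor is compared with the fastest time scale that it involves.

\item[(iv)] At that stage the number of degrees of freedom may be a power of $Y$, and a Diophantine condition on all harmonics would cost far too much. We therefore measure Fourier coefficients in $\ell^p$, with $p$ small. On most boxes the resonant harmonics carry a small fraction $\eta$ of the $\ell^p$ mass. Their norm is then reduced by the factor $\eta^{1/p}$, and they can be left in the remainder. All losses become polynomial in the dimension. Controlling small denominators by fractional moments is an idea from localization theory \cite{AM,Im}; see also \cite{DGHP}.

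\item[(v)] The constant $\iota$ given by the proof is very small, and $R_*$ depends on $\cT$. Infinitely many bodies in a bounded region, or of equal masses, are not covered.
\end{itemize}

\paragraph{1.2 Application to the planetary problem}
For finitely many planets, the existence of a positive measure set of quasi--periodic motions was stated by Arnold \cite{Ar}, who proved it for two planets in the plane. It was proved by Robutel \cite{Ro} for two planets in space, and by Herman and F\'ejoz \cite{Fe} and Chierchia and Pinzari \cite{CP11} in general; see also \cite{Pi}. In these works the number of planets is fixed before the smallness conditions are chosen.

We use the following form of the result. It is proved in \cite{CP11} by means of the \kam\ theorem \cite[Proposition 3]{CP10}, which provides the Lipschitz dependence on the frequency.

\medskip\noindent
{\it Consider a star and $N-1\ge2$ planets with masses $\mu\bar m_i$, the $\bar m_i>0$ being fixed. For $\mu$ small there are a bounded set $\Omega\subset\R^d$ of positive measure, made of Diophantine vectors, and a Lipschitz map $\T^d\times\Omega\ni(\theta,\omega)\mapsto\phi_\omega(\theta)\in\Sigma_0$ whose image $\cK_0$ has positive measure. Each $\phi_\omega$ is a real--analytic embedding which conjugates $\theta\mapsto\theta+\omega t$ to the flow. The orbits are well separated, nearly circular and nearly horizontal.}

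\medskip\noindent
Taking this system as the core, we find that most of its Kolmogorov set survives the addition of infinitely many planets.

\begin{theoremA}
For all $\e>0$ and $\Lambda>1$ there is $R$ such that, for every finite or infinite sequence of further planets satisfying {\rm(A$_3$)}, the regular data contain a subset of $\cK_0\times\prod_j\cS_j$ of probability at least $1-\e$.
\end{theoremA}

The rest of the paper is arranged as follows.
\begin{itemize}
\item In Sections \ref{core}--\ref{inter} we introduce coordinates and state the estimates on the interaction of a distant planet with the bodies inside its orbit.
\item In Section \ref{thmA} we deduce Theorem A from Theorem \ref{main}. In Section \ref{props} we prove the propositions of Section \ref{setup}.
\item In Section \ref{kam} we prove Theorem \ref{main}.
\end{itemize}

\section{The inner system as an oblate body}\label{setup}

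\subsection{Birkhoff normal form of the core}\label{core}

The torus $\cT$ is Lagrangian, because the symplectic form is exact and the linear flow on $\cT$ is minimal. On $\Sigma_0$, the rotations about $e_3$ form the Hamiltonian flow of the length $A_0$ of the angular momentum. This first integral has a constant value $A_*>0$ on $\cT$, so the rotations preserve $\cT$. As they commute with a minimal linear flow, they act on $\cT$ by $\f\mapsto\f+tv$, with $v\in\Z^d$.

By the equivariant Lagrangian neighbourhood theorem there are real--analytic symplectic coordinates $(J,\f)$ near $\cT=\{J=0\}$ in which the rotations are still given by this formula. Thus $A_0=A_*+v\cdot J$. Finitely many Birkhoff steps, which respect the symmetry, bring the Hamiltonian of the core to the form
\begin{equation}\label{bnf}
H_0=h_0(J)+P_0(J,\f),\qquad P_0={\rm O}(|J|^{102}),\qquad \det\partial^2h_0(0)\ne0 .
\end{equation}
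Fix $\varrho_0>0$, small, such that $H_0$ and the positions of the bodies of the core are holomorphic and bounded for $|J|\le2\varrho_0$, $|{\rm Im}\,\f|\le\varrho_0$. Let $r(t)$ be the largest integer power of $2$ not exceeding $t^{-1/25}$, and put
\[
\cN_R:=\{|J|_\infty\le r(R)\}.
\]

\subsection{Reduction of rotations}\label{red}

Let $\mu_j=m_jM_{j-1}/M_j$ and $w_j=\mu_j\sqrt{M_ja_j}$. For an ellipse of planet $j$ with semi--major axis $a$, eccentricity $e$ and inclination $\psi$ we use the rescaled Delaunay actions
\[
L=\sqrt{a/a_j},\qquad G=L\sqrt{1-e^2},\qquad \Theta=G\cos\psi .
\]
The angles are the mean anomaly $\ell$, the argument of the pericentre $g$ and the longitude of the node $\vartheta$. The symplectic form is $w_j(dL\wedge d\ell+dG\wedge dg+d\Theta\wedge d\vartheta)$, and the Kepler energy is ${\rm k}_j=-\mu_jM_j/(2a_jL^2)$. We write $x_j$ for the position as a function of these six variables. This function does not involve the masses.

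We build coordinates on $\Sigma_j$ by recursion. The construction is a version of the reduction in \cite{De,CP11}. Take a state in $\Sigma_{j-1}$, with angular momentum $A_{j-1}e_3$, and Delaunay variables for planet $j$. Put $c=w_jG$ and $A_j=A_{j-1}+w_j\Theta$. Define $\psi^+\in(0,\pi)$ and a small angle $\psi^-$ by
\begin{equation}\label{triangle}
\cos\psi^+=\cos\psi+\frac{c\sin^2\psi}{2A_j},\qquad A_{j-1}\sin\psi^-=c\sin\psi^+ .
\end{equation}
Let $\sR_j^+$ and $\sR_j^-$ be the rotations about the ascending node of the planet by the angles $\psi^+-\psi$ and $-\psi^-$. Applying $\sR_j^+$ to the planet and $\sR_j^-$ to system $j-1$, we obtain a state of system $j$. Its barycentric positions are
\begin{equation}\label{rec}
q_i^{(j)}=\sR_j^-q_i^{(j-1)}-\frac{m_j}{M_j}\sR_j^+x_j\quad(i<j),\qquad
q_j^{(j)}=\frac{M_{j-1}}{M_j}\sR_j^+x_j .
\end{equation}
Here and below, $i<j$ runs over all bodies of system $j-1$.

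Put $\sO_j=\sR_j^-\cdots\sR_1^-$. Let $\Xi_0$ be the state of the core, and let $\Xi_j$ be the state of planet $j$ with the given Delaunay variables, rotated by $\sO_j^{-1}\sR_j^+$. In Jacobi variables, the state of system $j$ just constructed is $\sO_j(\Xi_0,\dots,\Xi_j)$. Let $\PP$ denote the probability on $\cP$.

\begin{proposition}\label{reduction}
Let $R$ be large.
\begin{itemize}
\item[\rm(i)] The construction gives symplectic coordinates on $\Sigma_n$, in which the rotations about $e_3$ act by $\f\mapsto\f+tv$ on the core and by $\vartheta\mapsto\vartheta+t$ on each planet. The Hamiltonian is
\[
H_n=H_0+\sum_{j\le n}({\rm k}_j+m_jf_j),\qquad
f_j=-\sum_{i<j}m_i\Big(\frac1{|x_j-\tilde q_i|}-\frac1{|x_j|}\Big),
\]
where, in $f_j$, $\tilde q_i=(\sR_j^+)^{-1}\sR_j^-q_i^{(j-1)}$.
\item[\rm(ii)] Up to null sets, $\Xi=(\Xi_0,\Xi_1,\dots)$ is a Borel bijection of $\cP$, and $\PP(\Xi E)\le2\,\PP(E)$ for all Borel sets $E$.
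\end{itemize}
\end{proposition}

\subsection{The interaction with a distant planet}\label{inter}

We shall use the following conventions.
\begin{itemize}
\item $p=10^{-4}$ and $\kappa=10^{-5}$. Given $Y\ge R$, put $Y_+=Y^{1.02}$. The core and the planets with $a_j\le Y$ are \emph{old}. The planets with $Y<a_j\le Y_+$ are \emph{new}; there may be none. The remaining planets are ignored at this scale.

\item $C$ denotes constants which depend only on the core, $\cT$, $\Lambda$ and $\iota$. We write $u\lesssim u'$ if $u\le CY^{C'\iota}u'$ with an absolute constant $C'$. The symbol is used finitely many times. We choose $\iota$ so small that $C'\iota\le10^{-8}$ in all instances, and then $R_*$ large.

\item By (A$_3$), $a_{j+1}^\iota-a_j^\iota\ge\iota/2$. Hence
\begin{equation}\label{sum}
\sum_{l\ge j}a_l^{-b}\le Ca_j^{\iota-b}\qquad(b\ge2\iota),
\end{equation}
and the number $n$ of old and new degrees of freedom satisfies $n\lesssim1$.

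\item Greek indices label degrees of freedom, with actions $J_\alpha$ and angles $\f_\alpha$. Each has a weight $w_\alpha$, a radius $\varrho_\alpha$ and a frequency scale $\tau_\alpha$. For the core these are $1$, $\varrho_0$ and $1$. For planet $j$ we put $\delta_j=a_j^{-2\iota}$ and
\[
w_\alpha=w_j,\qquad \varrho_\alpha=\delta_j^3,\qquad
\tau_\alpha=a_j^{-3/2}\ \text{ for }\ell,\qquad \tau_\alpha=a_j^{-7/2}\ \text{ for }g,\vartheta .
\]
Let $\tau(k)=\max\{\tau_\alpha:k_\alpha\ne0\}$ and $\tau(0)=0$. The Hamiltonian vector field $X_F$ is $\dot\f_\alpha=w_\alpha^{-1}\partial_{J_\alpha}F$, $\dot J_\alpha=-w_\alpha^{-1}\partial_{\f_\alpha}F$.

\item A \emph{box} is a closed dyadic cube in action space. If $B$ has side $r$, then $U(B)$ and $U^-(B)$ are the complex polydiscs with the same centre and radii $r$ and $2r/3$. A box is \emph{admissible} if, on it, the core lies in $\cN_R$ and each planet $j$ involved lies in $\cS_j$, with $e\ge\delta_j$ and $\sin\psi\ge\delta_j$.

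\item For $F=\sum_kF_k(J)e^{\ii k\cdot\f}$, with $F_k$ holomorphic on $U=U(B)$, and widths $0<s_\alpha\le\varrho_\alpha/4$, let
\begin{equation}\label{norm}
\|F\|^p=\|F\|^p_{B,s}:=\sum_k\Big(\sup_U|F_k|\;e^{\sum_\alpha s_\alpha|k_\alpha|}\Big)^p,\qquad \langle F\rangle:=F_0 .
\end{equation}
If $F$ depends on parameters, each supremum is also taken over them. For vectors and matrices we take the largest norm of an entry.
\end{itemize}
The quasi--norm \eqref{norm} is complete and dominates the sup norm. It satisfies $\|F+F'\|^p\le\|F\|^p+\|F'\|^p$ and $\|FF'\|\le\|F\|\|F'\|$. In particular, a sum of $n$ terms costs a factor $n^{1/p}\lesssim1$.

We say that a real--analytic symplectic map $\Phi=\id+W$ of the old variables is \emph{controlled} if it commutes with the rotations about $e_3$ and
\begin{equation}\label{control}
\begin{gathered}
\|W_\alpha\|\le R^{-1/5}\ \text{ for the core},\qquad \|W_\alpha\|\le a_j^{-1/5}\ \text{ for planet }j,\\
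\|D\Phi\|,\ \|(D\Phi)^{-1}\|,\ \|D^2\Phi\|\le2 .
\end{gathered}
\end{equation}
Here $W_\alpha$ stands for both the action and the angle component. We extend $\Phi$ by the identity to the new variables.

\begin{proposition}\label{interaction}
Let $B$ be an admissible box of side $r(Y)$ in the old and new actions, and let $\Phi$ be controlled on it. For a new planet $j$, put $F_j=m_jf_j\circ\Phi$. Then:
\begin{itemize}
\item[\rm(i)] $\|X_{F_j}\|\lesssim Y^{-7/2}$.
\item[\rm(ii)] The part of $X_{F_j}$ made of the harmonics with $0<\tau(k)<Y^{-7/4}$ has norm $\lesssim Y^{-9/2}$.
\item[\rm(iii)] Up to an error of norm $\lesssim Y^{-9/2}$, the field $X_{\langle F_j\rangle}$ moves only the angles of planet $j$, with velocity
\begin{equation}\label{secular}
-\frac{m_j}{4w_ja_j^3}\,\Delta\,\nabla S(L,G,\Theta),\qquad S=\frac{3\Theta^2-G^2}{L^3G^5}.
\end{equation}
The function $\Delta$ depends only on the old actions. On $U(B)$ it satisfies $|\Delta|\ge|\Delta_*|/2$, and $\Delta$ and its first and second derivatives are $\lesssim1$.
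\end{itemize}
\end{proposition}

The function $S$ is the classical secular Hamiltonian of a satellite of an oblate planet \cite{Br}. Its torsion in the degenerate actions never vanishes:
\begin{equation}\label{torsion}
\det\partial^2_{(G,\Theta)}S=-\frac{72\,(G^2+5\Theta^2)}{L^6G^{12}} .
\end{equation}

\begin{proposition}\label{boxes}
For a new planet $j$, the admissible boxes of side $r(Y)$ in $(L,G,\Theta)$ cover $\cS_j$ up to a set of probability at most $Ca_j^{-2\iota}$.
\end{proposition}

\subsection{Proof of Theorem A}\label{thmA}

We assume Theorem \ref{main}. Condition (A$_2$) holds on every torus $\cT_\omega=\phi_\omega(\T^d)$, since the orbits are nearly horizontal.

We claim that (A$_1$) holds at every Lebesgue density point $\omega_0\in\Omega$. In Birkhoff coordinates at $\cT_{\omega_0}$ we have $\dot\f=\omega_0+TJ+{\rm O}(|J|^2)$, with $T$ symmetric. For $\omega\in\Omega$ near $\omega_0$, the torus $\cT_\omega$ lies in $|J|\le C|\omega-\omega_0|$, and the time average of $\dot\f$ on it is $\omega$. If $Tu=0$ for a unit vector $u$, then $|u\cdot(\omega-\omega_0)|\le C|\omega-\omega_0|^2$. This is impossible at a density point.

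For an integer $l$, let $\Omega_l$ be the set of density points $\omega$ with the following property: $R_*\le l$ and, for all $R\ge l$, the set $\cN_R$ contains the closed $R^{-1/25}/l$--neighbourhood of $\cT_\omega$ and has volume at most $lR^{-d/25}$. These sets increase to the set of all density points. Since $\phi$ is Lipschitz, we can fix $l$ so that the tori with $\omega$ outside the closure of $\Omega_l$ have probability at most $\e/2$ in $\cK_0$.

That closure is covered by ${\rm O}(R^{d/25})$ closed balls centred in $\Omega_l$, of radius $R^{-1/25}/(l\,{\rm Lip}\,\phi)$. The sets $\cN_R$ attached to the centres cover the corresponding tori, and their total volume is bounded as $R\to\infty$. Applying Theorem \ref{main} to each of them, we find that the data which are not regular lie in a set of probability at most $\e/2+{\rm O}(R^{-\iota/2})$. \qed

\subsection{Proof of Propositions \ref{reduction}, \ref{interaction} and \ref{boxes}}\label{props}

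\begin{proof}[Proof of Proposition \ref{reduction}]
(i) Since $\sum w_j$ is small, all the $A_j$ are close to $A_*$. Equations \eqref{triangle} are the laws of cosines and of sines for the triangle with sides $A_{j-1}$, $c$, $A_j$. Hence the two rotated angular momenta add up to $A_je_3$.

Let $\sR$ be the rotation by an angle $\sigma$ about the horizontal unit vector ${\sf n}$ of longitude $\vartheta$. The form $\sR^{-1}d\sR$ corresponds to the vector $(\sR^{-1}e_3-e_3)d\vartheta+{\sf n}\,d\sigma$. So applying $\sR$ to a system with angular momentum ${\sf A}\perp{\sf n}$ changes its Liouville form by $(\sR{\sf A}-{\sf A})\cdot e_3\,d\vartheta$. For our two rotations these changes add up to $(A_j-A_{j-1}-w_j\Theta)d\vartheta=0$. The construction is therefore symplectic, and it clearly commutes with rotations about $e_3$.

The formula for $H_n$ follows from the splitting of the kinetic energy in Jacobi variables and from the rotation invariance of $H_{j-1}$ and ${\rm k}_j$.

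(ii) Fix the variables of system $j-1$. Then $\Xi_j$ is obtained by applying $(\sR_j^-)^{-1}\sR_j^+$ and then the fixed rotation $\sO_{j-1}^{-1}$. The latter preserves $\cS_j$ and its measure. The former changes only the inclination, which becomes $\psi^++\psi^-$. By the law of cosines,
\[
\cos(\psi^++\psi^-)=\cos\psi-\frac{c\sin^2\psi}{2A_{j-1}} .
\]
As a function of $\cos\psi$ this is a bijection of $[-1,1]$ with derivative $A_j/A_{j-1}$. Thus $\Xi$ is triangular and bijective, and $(\Xi_0,\dots,\Xi_n)$ has Jacobian $A_n/A_0\in[\frac12,2]$. The inequality follows for cylinder sets, hence for Borel sets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{interaction}]
\textbf{Step 1.} \emph{Functions of few variables.}
Let $F$ depend on the coordinates of two planets, or of the core and one planet, and on at most three further variables $u_l$. Assume that $F$ is holomorphic and bounded by $1$ when each coordinate is within $\varrho_\alpha$ of a point of $B\times\T^n$ and $|u_l|\le1$. We claim that
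\begin{equation}\label{few}
\|V_\alpha\|\le\varrho_\alpha/4,\quad \|u_l\|\le1/2\quad\Longrightarrow\quad
\|F(\id+V,u)\|\le C\prod_\alpha\varrho_\alpha^{-1/p},
\end{equation}
the product being over the degrees of freedom on which $F$ depends.

Indeed, expand $F((J,\f)+V,u)$ in Fourier series in $\f$ and in Taylor series in $(V,u)$. By Cauchy's inequalities, the term with harmonic $k$ and Taylor multi--index $\lambda$ has norm at most $e^{-\sum\varrho_\alpha|k_\alpha|/4}\,2^{-|\lambda|}$. Summing the $p^{\rm th}$ powers gives \eqref{few}.

\medskip\noindent\textbf{Step 2.} \emph{The quadrupole.}
Keep $\Phi$ fixed, and regard the masses of the planets as complex parameters with $|m_l|\le a_l^{-4}$. In this step all functions are evaluated at $\Phi+t$, where $t$ is a further parameter: a constant vector with $|t_\alpha|\le2^{-1/p}\varrho_\alpha/4$. By \eqref{control}, $V=W+t$ is allowed in \eqref{few}. For a body $i$ of the core, let $x_i=q_i^{(0)}$ and $a_i=1$.

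We have $e,\sin\psi\ge\delta_l$ on $B$. So on the $\delta_l^3$--neighbourhood the function $x_l$ is holomorphic, and it lies within $C\delta_l^2a_l$ of a real point of the shell. From \eqref{triangle},
\[
\sin\psi^+=\sin\psi\,\Big(1-\frac{c\cos\psi}{A_l}-\frac{c^2\sin^2\psi}{4A_l^2}\Big)^{1/2}.
\]
Hence $\sR_l^\pm-1$ is holomorphic and ${\rm O}(|w_l|)$, as a function of the variables of planet $l$ and of $A_{l-1}$ in the disc $|A_{l-1}-A_*|\le A_*/2$. As $A_{l-1}$ is affine in the actions and $\varrho_0$ is small, $\|A_{l-1}-A_*\|\le A_*/4$. Thus \eqref{few} gives
\[
\|x_l\|\le a_l^{1.1},\qquad \|x_l\|\lesssim a_l,\qquad \|\sR_l^\pm-1\|\le a_l^{-3}.
\]
Let system $j_0$ be the old system. Inserting these bounds in \eqref{rec} and using \eqref{sum}, we get
\[
\|\tilde q_i-x_i\|\le1/2\quad(i<j),\qquad \|\tilde q_i-q_i^{(j_0)}\|\lesssim a_iY^{-3}\quad(i\text{ old}).
\]
Put $\cQ=\sum_{\rm old}m_i\,q_i^{(j_0)}\otimes q_i^{(j_0)}$. It follows that $\|\cQ\|\lesssim1$ and $\|\sum_{i<j}m_i\tilde q_i\otimes\tilde q_i-\cQ\|\lesssim Y^{-2}$.

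Now expand $|x_j-q|^{-1}$ in $q$ to second order, and evaluate the remainder at $q=x_i+u$, with $|u|_\infty\le1$. By (A$_3$), shell $j$ is at distance at least $a_j^{1-\iota}/2$ from the preceding shells and from the core. This is much larger than $C\delta_j^2a_j$. So the remainder is holomorphic on the domain of Step 1, and it is $\lesssim a_i^3/a_j^4$ there. This follows from Taylor's formula if $a_i\le a_j/C$, and from a bound on each term otherwise.

Apply \eqref{few} with $u=\tilde q_i-x_i$ and sum over $i$. The terms of order one cancel, because $\sum m_i\tilde q_i=0$. We obtain
\begin{equation}\label{quad}
\|f_j\|\lesssim a_j^{-3},\qquad \|f_j-\hat f_j\|\lesssim a_j^{-4},\qquad
\hat f_j:=-\frac{3\,x_j\cdot\cQ x_j-|x_j|^2\,{\rm tr}\,\cQ}{2|x_j|^5}.
\end{equation}
By Cauchy's inequalities in $t$, the bounds for $f_j$, $f_j-\hat f_j$ and $\cQ$ also hold for their first and second derivatives, evaluated at $\Phi$.

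\medskip\noindent\textbf{Step 3.} \emph{Dependence on the other bodies.}
Let $F$ be $f_j$ or one of its first derivatives with respect to the variables of planet $j$. Let $\partial$ be a derivative with respect to a variable of a planet $i<j$. Then $\partial F$ vanishes when $m_i=0$. Schwarz's lemma in $m_i$, applied to each Fourier coefficient, gives for the true masses
\[
w_i^{-1}\|(\partial F)\circ\Phi\|\lesssim w_i^{-1}m_ia_i^4a_j^{-3}\lesssim a_j^{1/2}.
\]
The components of $X_F\circ\Phi$ along the core are $\lesssim a_j^{-3}$. Now $X_{F\circ\Phi}=(D\Phi)^{-1}X_F\circ\Phi$, and $D\Phi$ mixes only old variables. Hence
\begin{equation}\label{others}
\text{the components of $X_{F\circ\Phi}$ not belonging to planet $j$ are $\lesssim a_j^{1/2}$.}
\end{equation}
So those components of $X_{F_j}$ are $\lesssim m_ja_j^{1/2}\le Y^{-9}$, which is negligible in (i)--(iii). The components of planet $j$ are $\pm(m_j/w_j)F\circ\Phi$, with $F$ a first derivative of $f_j$, and $m_j/w_j\le Ca_j^{-1/2}$. With \eqref{quad}, this proves (i).

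A harmonic with $\tau(k)<Y^{-7/4}$ involves only angles $g$, $\vartheta$ of planets with $a_i>Y^{1/2}$. Let $\f_\beta$ be such an angle, with $i\ne j$. The part of $F\circ\Phi$ with $k_\beta\ne0$ has norm at most $\|\partial_{\f_\beta}(F\circ\Phi)\|$, which is $\lesssim w_ia_j^{1/2}$ by \eqref{others}. Its contribution to $X_{F_j}$ is therefore $\lesssim w_i\lesssim Y^{-19/4}$. Only the harmonics in the angles $g$, $\vartheta$ of planet $j$ itself remain to be considered.

\medskip\noindent\textbf{Step 4.} \emph{The average.}
By \eqref{quad} we may replace $f_j$ by $\hat f_j$, at a cost $\lesssim a_j^{-9/2}$ in the components of planet $j$. We must then average $\hat f_j\circ\Phi$ over $\ell$ and over all old angles.

Since $\Phi$ commutes with rotations about $e_3$, the tensor $\langle\cQ\circ\Phi\rangle$ is invariant under them. So it is diagonal, with two equal horizontal entries. Let $\Delta$ be the horizontal entry minus the vertical one. The average over the old angles is $-\Delta\,(|x_j|^2-3(x_j\cdot e_3)^2)/(2|x_j|^5)$. Integrating over $\ell$ by means of the true anomaly gives
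\[
-\frac{\Delta\,(3\cos^2\psi-1)}{4a^3(1-e^2)^{3/2}}=-\frac{\Delta\,S}{4a_j^3}.
\]
This does not depend on $g$ and $\vartheta$, which proves (ii) and \eqref{secular}.

The upper bounds on $\Delta$ and its derivatives follow from Step 2, \eqref{control} and the chain rule. Finally, as $R\to\infty$, the tensor $\cQ\circ\Phi$ tends to the tensor of the core at the point $(0,\f)\in\cT$, uniformly in all the data. Hence $\Delta\to\Delta_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boxes}]
In the variables $(a/a_j,e,\cos\psi)$ the Liouville measure has density $\frac12e\sqrt{a/a_j}$. The set $\cS_j$ is given by $a(1-e)\ge a_j$ and $a(1+e)\le b_j$. Its volume is comparable to $b^3$, where $b=b_j/a_j-1\ge a_j^{-\iota}$. The subset where $e<2\delta_j$ or $\sin\psi<2\delta_j$ thus has probability at most $C\delta_j^2/b^2\le Ca_j^{-2\iota}$.

On a box which meets the rest of $\cS_j$, the functions $a/a_j$, $e$ and $\sin\psi$ oscillate by $\lesssim r(Y)$. Such a box is admissible unless it meets one of the surfaces $a(1-e)=a_j$, $a(1+e)=b_j$. These exceptions have probability $\lesssim r(Y)$, which is smaller than $a_j^{-2\iota}$.
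\end{proof}

\section{Quantitative \kam\ theory in growing dimension}\label{kam}

\subsection{Proof of Theorem \ref{main}}

For a function $h(J)$, put $\omega_\alpha=w_\alpha^{-1}\partial_\alpha h$, where $\partial_\alpha=\partial_{J_\alpha}$. We say that $h$ has \emph{twist $\Gamma$} on a box $B$ if
\begin{equation}\label{twist}
|\partial_\beta\omega_\alpha|\le\Gamma\min\{\tau_\alpha,\tau_\beta\},\qquad
|\partial_\beta\partial_\gamma\omega_\alpha|\le\Gamma\tau_\alpha\qquad\text{on }U^-(B),
\end{equation}
and if, on $B$, the matrix $T=(\tau_\alpha^{-1}\partial_\beta\omega_\alpha)$ has an inverse with entries bounded by $\Gamma$.

A \emph{normal form at scale $Y$} consists of an admissible box $B$ of side $r(Y)$ in the old actions, widths $s$, and a real--analytic symplectic map $\Phi$, commuting with rotations about $e_3$, such that the Hamiltonian $H$ of the old system satisfies
\begin{equation}\label{NF}
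H\circ\Phi=h(J)+P(J,\f),\qquad h\text{ has twist }Y^\kappa\text{ on }B,\qquad \|X_P\|_{B,s}\le Y^{-4}.
\end{equation}

\begin{lemma}[\kam\ step]\label{step}
Take a normal form at scale $Y$, with $\Phi$ controlled and $s_\alpha\ge\varrho_\alpha/8$. Let $B^\sharp$ be the product of $B$ with one admissible box of side $r(Y)$ for each new planet, and give the new angles the widths $\varrho_\alpha/4$. Divide $B^\sharp$ into boxes $B_+$ of side $r(Y_+)$. All of them, except for a fraction $2Y^{-p}$, carry a normal form at scale $Y_+$, with widths $s_\alpha-2Y^{-7\iota}$ and map $\Phi_+=\Phi\circ\Psi$, such that:
\begin{itemize}
\item[\rm(i)] $B_+$ is at distance at least $r(Y_+)$ from $\partial B^\sharp$, the map $\Psi$ is injective on $B_+\times\T^n$, and $\|\Psi-\id\|\le Y^{-3/10}$;
\item[\rm(ii)] $\|\Phi_+-\Phi\|\le Y^{-1/4}$, and $D\Phi$, $(D\Phi)^{-1}$, $D^2\Phi$ change in norm by at most $Y^{-1/5}$;
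\item[\rm(iii)] the old frequencies change by at most $Y^{-3}$.
\end{itemize}
Moreover, for any given $k$ with $0<|k|_1\le Y^{8\iota}$, we have $|\omega_+\cdot k|\ge Y^{-1/20}\tau(k)$ on $B_+$, except for a further fraction $Y^{-p}$ of the boxes.
\end{lemma}

The lemma is proved in Section \ref{steproof}. We first derive the theorem from it.

\medskip\noindent\textbf{Step 1.} \emph{Iteration.}
Let $Y_0=R$ and $Y_{\nu+1}=Y_\nu^{1.02}$. At scale $Y_0$ only the core is old. We take $\Phi=\id$, widths $\varrho_0/4$, and the $2^d$ boxes which make up $\cN_R$. By \eqref{bnf}, $\|X_{P_0}\|\le C\,r(R)^{101}\le R^{-4}$, and $h_0$ has twist $C\le R^\kappa$. So \eqref{NF} holds.

Apply Lemma \ref{step} repeatedly, to all boxes obtained and all choices of $B^\sharp$. We check that its hypotheses persist. A planet $j$ is new at a scale $Y\ge a_j^{1/1.02}$. By (ii), its components of $W$ remain below $CY^{-1/4}\le a_j^{-1/5}$. Its widths lose at most $CY^{-7\iota}\le\varrho_\alpha/8$ in total. The same holds for the core, with $Y=R$. The $p^{\rm th}$ powers of the last three norms in \eqref{control} remain below $1+\sum_\nu Y_\nu^{-p/5}\le2^p$.

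\medskip\noindent\textbf{Step 2.} \emph{Measure estimate.}
For a box $B$ of side $r$, let $B^\circ$ be the set of its points at distance at least $r^2$ from $\partial B$. For a box of generation $\nu$, let $E(B)\subset\cP$ be the closed cylinder set with base $\Phi(B^\circ\times\T^n)$, where $\T^n$ is the torus of the angles present at that generation.

By (i), $\Psi$ maps $B_+\times\T^n$ into $(B^\sharp)^\circ\times\T^n$, and it maps $B_+^\circ\times\T^n$ into the interior of $B_+\times\T^n$. By induction, each $\Phi$ is injective on $B\times\T^n$, the sets $E(B)$ of one generation are disjoint, and $E(B_+)\subset E(B)$. Put
\[
\cK=\bigcap_\nu\ \bigcup_{B\text{ of generation }\nu}E(B).
\]
The maps $\Phi$ preserve volume, and ${\rm vol}\,B^\circ/{\rm vol}\,B\to1$ as $\nu\to\infty$. By Proposition \ref{boxes}, Lemma \ref{step} and \eqref{sum},
\[
\PP(\cP\setminus\cK)\le C\sum_ja_j^{-2\iota}+2\sum_\nu Y_\nu^{-p}\le CR^{-\iota}.
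\]

\medskip\noindent\textbf{Step 3.} \emph{The tori.}
A point $z\in\cK$ determines a chain of boxes $B_\nu$, with maps $\Phi_\nu$ and frequencies $\omega_\nu$. The boxes shrink to a point $J_*$, whose projections lie in every $B_\nu^\circ$. By (ii), each component of $\Phi_\nu(J_*,\cdot)$ converges uniformly. The limit $\Phi_*$ is a continuous map from $\T^d\times\prod_j\T^3$ to $\bigcap_\nu E(B_\nu)$.

For a point of this intersection, let $z_\nu\in B_\nu^\circ\times\T^n$ be the preimage of its old coordinates under $\Phi_\nu$. By (i), each component of $z_\nu$ converges, at the rate $CY_\nu^{-3/10}$, and the limit has the form $(J_*,\theta)$. By \eqref{control}, the point is $\Phi_*(\theta)$. Conversely, for the point $\Phi_*(\theta)$ the limit is $(J_*,\theta)$, again by (i). Thus $\Phi_*$ is injective and its image contains $z$.

By (iii), $\omega_\nu(J_*)$ converges componentwise to a vector $\omega$. Fix an integer vector $k\ne0$ of finite support. By the last assertion of Lemma \ref{step} and the Borel--Cantelli lemma, for almost every $z\in\cK$ and all large $\nu$,
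\[
|\omega\cdot k|\ge Y_\nu^{-1/20}\tau(k)-C|k|_1Y_\nu^{-3}>0 .
\]
After removing a null set from $\cK$, the frequencies are therefore rationally independent.

\medskip\noindent\textbf{Step 4.} \emph{Newton's equations.}
Since $\sum w_j<\infty$, the rotations $\sO_j$ converge uniformly to a rotation $\sO$ (for a finite sequence, $\sO$ is the last one). Put $K=(\sO\,\Xi)\circ\Phi_*$, which is continuous.

This map is injective. Indeed, suppose that two points have the same image under $\sO\,\Xi$. Their images under $\Xi$ then differ by a rotation which fixes the angular momentum of the core, hence by a rotation about $e_3$. By equivariance this rotation fixes the common image, so it is the identity. By compactness, $K$ is an embedding.

By \eqref{NF} and \eqref{control}, the curve $\Phi_\nu(J_*,\theta+\omega_\nu(J_*)t)$ satisfies Hamilton's equations of the old system up to an error $\lesssim Y_\nu^{-4}$. The Jacobi position and velocity of a fixed body have partial derivatives, with respect to our coordinates, which are bounded independently of $\nu$. So each of Newton's equations for the old system holds along this curve up to an error which tends to zero.

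As $\nu\to\infty$, the position and velocity of each body converge, locally uniformly in $t$, to those of $K(\theta+\omega t)$. The forces converge as well, since the total mass is finite and the mutual distances are bounded below. Hence $K(\theta+\omega t)$ solves \eqref{newton}. If $z=\Phi_*(\theta)$, the constant rotation $\sO(z)^{-1}$ turns it into a solution with initial datum $\Xi(z)$.

The torus of Step 3 lies in $\cP$, so the ellipses stay in their shells. On it, $L$, $G$, $\Theta$ vary by at most $2a_j^{-1/5}$, while $e,\sin\psi\ge\delta_j$. The true inclination differs from $\psi$ by at most $C\sum_{l\ge j}w_l$. This gives the bound $a_j^{-1/6}$ on the elements.

All data in $\Xi(\cK)$ are therefore regular. By Step 2 and Proposition \ref{reduction}(ii), they have probability at least $1-2CR^{-\iota}\ge1-R^{-\iota/2}$. \qed

\subsection{Proof of Lemma \ref{step}}\label{steproof}

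We use twice the following averaging result, which is proved in Section \ref{nf}. Its estimates do not involve the weights $w_\alpha$.

\begin{proposition}[Averaging on most boxes]\label{average}
Let $B$ be a box of side $r\le Y^{-1/25}$ in $n\lesssim1$ actions. Divide it into boxes $B'$ of side $r'=r/m$, where $m\ge\frac12Y^{4p}$ and $r'\ge Y^{-1/20}$. Let $h$ have twist $Y^{1.1\kappa}$ on $B$. Let $P$ be real--analytic and invariant under rotations about $e_3$, and assume that, for some $\tau>0$,
\[
\|X_P\|_{B,s}\le\e\le Y^{-0.42}\,\tau,\qquad s':=s-Y^{-7\iota}>0 .
\]
Let $P^{<}$ be the part of $P$ with $\tau(k)<\tau$, the mean included.

Then all the $B'$, except for a fraction $Y^{-p}$, do not touch $\partial B$ and carry a real--analytic symplectic map $\Psi$, injective on $B'\times\T^n$ and commuting with those rotations, such that
\[
(h+P)\circ\Psi=h+P^<+P',\qquad \|X_{P'}\|\lesssim\e\,Y^{-2}+\frac{\e^2}{\tau r'^3}.
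\]
Moreover, for all functions $F$,
\begin{equation}\label{close}
\begin{gathered}
\|\Psi-\id\|\lesssim Y^{-0.32},\qquad \|(D\Psi)^{\pm1}-1\|\lesssim Y^{-0.27},\qquad \|D^2\Psi\|\lesssim Y^{-0.22},\\
\|F\circ\Psi-F\|\lesssim Y^{-0.27}\|F\|_{B,s}.
\end{gathered}
\end{equation}
The norms on the left are those of $(B',s')$. Finally, for any given $k$ with $\tau(k)\ge\tau$ and $|k|_1\le Y^{8\iota}$, we have $|\omega\cdot k|\ge\frac12Y^{2\kappa}r'\tau(k)$ on $B'$, except for a fraction $Y^{-3p}$ of the boxes.
\end{proposition}

We also need a remark. Suppose that $h$ has twist $\Gamma\lesssim Y^\kappa$ on a box of side at least $Y^{-1/20}$. Add to $h$ a function of the actions whose vector field has norm $\lesssim Y^{-4}$. By Cauchy's inequalities, the derivatives in \eqref{twist} change by $\lesssim Y^{-3.9}$. On the other hand,
\[
\tau_\alpha\ge Y_+^{-7/2}=Y^{-3.57}\qquad\text{for all }\alpha .
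\]
By a Neumann series for $T^{-1}$, the sum has twist $2\Gamma$. This argument concerns only the map $\omega$, which need not come from a function $h$.

\medskip\noindent\textbf{Step 1.} \emph{Adding the new planets.}
Composed with $\Phi$, the Hamiltonian of the enlarged system is $h^\sharp+P^\sharp$, where
\[
h^\sharp=h+\sum_{j\ \rm new}\big({\rm k}_j+\langle F_j\rangle\big),\qquad
P^\sharp=P+\sum_{j\ \rm new}\big(F_j-\langle F_j\rangle\big).
\]
We claim that $h^\sharp$ has twist $\lesssim Y^\kappa$ on $B^\sharp$. By the remark, we may drop the errors in Proposition \ref{interaction}(iii). The old frequencies are then unchanged. Those of a new planet $j$ are the sum of $(\sqrt{M_j}\,a_j^{-3/2}L^{-3},0,0)$ and \eqref{secular}, where $m_j/(w_ja_j^3)$ is comparable to $a_j^{-7/2}$. They depend only on the actions of that planet and on the old actions, whose scales $\tau_\beta$ are at least $a_j^{-7/2}$. This gives \eqref{twist}.

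The matrix $T$ becomes block triangular, and the entries of its new rows are $\lesssim1$. Its diagonal blocks are the old matrix and one $3\times3$ block for each new planet. The first row of such a block is $(-3\sqrt{M_j}L^{-4},0,0)$, up to $\lesssim a_j^{-2}$. By \eqref{torsion} and the lower bound on $|\Delta|$, its lower right $2\times2$ corner has an inverse with entries $\lesssim1$. So the same is true of the whole block, and the claim follows.

\medskip\noindent\textbf{Step 2.} \emph{The fast harmonics.}
By \eqref{NF} and Proposition \ref{interaction}(i), $\|X_{P^\sharp}\|\lesssim Y^{-7/2}$. Apply Proposition \ref{average} on $B^\sharp$, with $r'=r(Y^{1.01})$ and $\tau=Y^{-7/4}$. Then $\|X_{P'}\|\lesssim Y^{-5}$. By \eqref{NF} and Proposition \ref{interaction}(ii), $\|X_{P^<}\|\lesssim Y^{-4}$. On each retained box we get a map $\Psi_1$ and a Hamiltonian $h^\sharp+P_1$, with $\|X_{P_1}\|\lesssim Y^{-4}$.

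\medskip\noindent\textbf{Step 3.} \emph{All harmonics.}
On each of these boxes apply Proposition \ref{average} again, with $r'=r(Y_+)$ and $\tau=Y^{-3.57}$. This is allowed, since $\e/\tau\lesssim Y^{-0.43}$. Now $P^<=\langle P_1\rangle$. We get a map $\Psi_2$ and a Hamiltonian $h_++P_+$, with $h_+=h^\sharp+\langle P_1\rangle$ and
\[
\|X_{P_+}\|\lesssim Y^{-6}+Y^{-8+3.57+0.15}\lesssim Y^{-4.28}.
\]
Hence $\|X_{P_+}\|\le Y^{-4.08}=Y_+^{-4}$. By the remark, $h_+$ has twist $\lesssim Y^\kappa$, and this is at most $Y_+^\kappa=Y^{\kappa+2\cdot10^{-7}}$. So \eqref{NF} holds at scale $Y_+$.

Put $\Psi=\Psi_1\circ\Psi_2$. Items (i) and (ii) follow from Proposition \ref{average}, \eqref{control} and the chain rule. The old frequencies are changed only by the $\langle F_j\rangle$ and by $\langle P_1\rangle$, which gives (iii). The last assertion follows from the last assertion of Proposition \ref{average}, because $\langle P_1\rangle$ changes $\omega\cdot k$ by $\lesssim Y^{-0.43}\tau(k)$. \qed

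\subsection{Normal form theory}\label{nf}

We now prove Proposition \ref{average}. Once a box $B'$ is fixed, $\|\cdot\|_{\rho,s}$ denotes the norm \eqref{norm} on the polydisc of radius $\rho$ about its centre. For $\rho\le4r'$ this polydisc lies in $U^-(B)$.

\begin{lemma}\label{comp}
If $\|V\|_{\rho-r',s-r'}$ and $\|V'\|_{\rho-r',s-r'}$ are at most $Y^{-1/5}r'$, then
\[
\|F\circ(\id+V)-F\circ(\id+V')\|_{\rho-r',s-r'}\lesssim\frac1{r'}\,\|F\|_{\rho,s}\,\|V-V'\|_{\rho-r',s-r'} .
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be a multi--index in the $2n$ variables. Cauchy's inequalities for the actions, and $|k_\alpha|^l/l!\le r'^{-l}e^{r'|k_\alpha|}$ for the angles, give
\[
\|\partial^\lambda F/\lambda!\|_{\rho-r',s-r'}\le r'^{-|\lambda|}\|F\|_{\rho,s}.
\]
Expand both compositions in Taylor series, and write $V^\lambda-V'^\lambda$ as a telescopic sum of $|\lambda|$ terms. Put $\xi=Y^{-p/5}$. The $p^{\rm th}$ power of the left side is then at most $(\|F\|\,\|V-V'\|/r')^p$ times
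\[
\sum_\lambda|\lambda|\,\xi^{|\lambda|-1}=2n(1-\xi)^{-2n-1}\le4n,
\]
since $n\xi$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{average}]
\textbf{Step 1.} \emph{Choice of the boxes.}
Call $k$ \emph{relevant} if $\tau(k)\ge\tau$ and $|k|_1\le Y^{8\iota}$. Call a relevant $k$ \emph{resonant} for $B'$ if $|\omega\cdot k|<Y^{2\kappa}r'\tau(k)$ at the centre of $B'$, and \emph{good} otherwise. By \eqref{twist}, $\omega\cdot k$ varies by $\lesssim Y^{1.1\kappa}r'\tau(k)$ on the polydisc of radius $4r'$. So for good $k$ we have, on this polydisc,
\begin{equation}\label{divisor}
|\omega\cdot k|\ge\tfrac12Y^{2\kappa}r'\tau(k).
\end{equation}

Fix a relevant $k$. The gradient of $\omega\cdot k$ is the row vector $(k_\alpha\tau_\alpha)$ multiplied by $T$. Hence, for some $\beta$, we have $|\partial_\beta(\omega\cdot k)|\ge\tau(k)/(nY^{1.1\kappa})$ at the centre of $B$. By \eqref{twist} this derivative varies by $\lesssim Y^{1.1\kappa}r\,\tau(k)$ on $B$, so half of the lower bound holds on all of $B$.

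In each row of $m$ boxes in the direction $\beta$, the harmonic $k$ is therefore resonant for $\lesssim Y^{3.1\kappa}$ boxes. As $\kappa=p/10$, it is resonant for at most a fraction $Y^{-3p}$ of all the $B'$. This proves the last assertion of the proposition.

Let $P^{\rm res}$ and $P^{\rm good}$ be the parts of $P$ made of the harmonics which are resonant and good for $B'$. The individual terms of the sum \eqref{norm} on $U(B)$ do not depend on $B'$. So the average over $B'$ of $\|X_{P^{\rm res}}\|^p_{B,s}$ is at most $2nY^{-3p}\e^p$. By Markov's inequality, outside a fraction $\frac12Y^{-p}$ of the boxes,
\begin{equation}\label{res}
\|X_{P^{\rm res}}\|_{B,s}\le(4nY^{-2p})^{1/p}\,\e\lesssim Y^{-2}\e .
\end{equation}
We also discard the boxes which touch $\partial B$. They form a fraction at most $2n/m\le\frac12Y^{-p}$.

The remaining part $P^{\rm tail}=P-P^<-P^{\rm good}-P^{\rm res}$ has only harmonics with $|k|_1>Y^{8\iota}$. Therefore
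\begin{equation}\label{tail}
\|X_{P^{\rm tail}}\|_{B,s'}\le e^{-Y^\iota}\e .
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{The homological equation.}
Fix a retained box, and let
\[
\chi=\sum_{k\ \rm good}\frac{P_k}{\ii\,\omega\cdot k}\,e^{\ii k\cdot\f}.
\]
By \eqref{divisor}, the action components of $X_\chi$ have norm at most $\e/(\tau r')$. For the angle components we use the symmetry $w_\alpha^{-1}\partial_\alpha\omega_\beta=w_\beta^{-1}\partial_\beta\omega_\alpha$, which gives
\[
\frac{\partial_\alpha\chi_k}{w_\alpha}=\frac{w_\alpha^{-1}\partial_\alpha P_k}{\ii\,\omega\cdot k}
-\sum_\beta\frac{k_\beta P_k}{w_\beta}\;\frac{\partial_\beta\omega_\alpha}{\ii\,(\omega\cdot k)^2}.
\]
Up to factors of modulus one, $w_\alpha^{-1}\partial_\alpha P_k$ and $k_\beta P_k/w_\beta$ are Fourier coefficients of $X_P$. Moreover $|\partial_\beta\omega_\alpha|\le Y^{1.1\kappa}\tau(k)$ whenever $k_\beta\ne0$. Hence
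\[
\|X_\chi\|_{4r',s}\lesssim\zeta:=\frac{\e}{\tau r'^2},
\qquad \zeta\le Y^{-0.32},\quad \frac\zeta{r'}\le Y^{-0.27},\quad \frac{\zeta}{r'^2}\le Y^{-0.22}.
\]

\medskip\noindent\textbf{Step 3.} \emph{The flow.}
The flow $\Psi^t=\id+V(t)$ of $\chi$ solves
\[
V(t)=\int_0^tX_\chi\circ(\id+V(t'))\,dt'.
\]
Treat $t\in[0,1]$ as a parameter in \eqref{norm}. Integration in $t$ then acts on each Fourier coefficient separately and does not increase the norm. By Lemma \ref{comp}, the right side is a contraction of the ball $\|V\|_{3r',s-r'}\le Y^{-1/5}r'$, for the metric $\|V-V'\|^p$. Its fixed point satisfies $\|V\|\lesssim\zeta$.

In the norm $\|\cdot\|_{2r',s-2r'}$, Cauchy's inequalities and a Neumann series give $\|(D\Psi^t)^{\pm1}-1\|\lesssim\zeta/r'$ and $\|D^2\Psi^t\|\lesssim\zeta/r'^2$. Since $2r'\le Y^{-7\iota}$, these bounds and Lemma \ref{comp} prove \eqref{close} for $\Psi=\Psi^1$.

The set of good harmonics is symmetric under $k\mapsto-k$, and $\chi$ contains only harmonics of $P$. So $\chi$ is real and invariant under rotations about $e_3$. Its flow is symplectic, injective and equivariant.

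\medskip\noindent\textbf{Step 4.} \emph{The remainder.}
By the definition of $\chi$, we have $\frac d{dt}h\circ\Psi^t=-P^{\rm good}\circ\Psi^t$. Thus $(h+P)\circ\Psi=h+P^<+P'$, with
\[
P'=P^{\rm res}+P^{\rm tail}+(P\circ\Psi-P)-\int_0^1\big(P^{\rm good}\circ\Psi^t-P^{\rm good}\big)\,dt .
\]
The vector fields of the first two terms are bounded in \eqref{res} and \eqref{tail}. For the last two, use $X_{F\circ\Psi^t}=(D\Psi^t)^{-1}X_F\circ\Psi^t$ with $F=P$ and $F=P^{\rm good}$. By Step 3 and Lemma \ref{comp}, again with $t$ as a parameter, their vector fields have norm $\lesssim\e\zeta/r'=\e^2/(\tau r'^3)$.
\end{proof}

\end{document}
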